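\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fA}{\mathfrak{A}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The gonality of very general abelian varieties]{A superquadratic lower bound for the gonality of very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every curve on a very general complex abelian variety of large dimension $g$ has gonality greater than $10^{-4}g^{9/4}$. The covering gonality therefore grows faster than the number of moduli. The proof combines the Ax--Schanuel theorem with a study of the tropical limits of a pencil along a chain of partial degenerations.
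\end{abstract}

\maketitle

\section{Introduction}

Mumford \cite{Mu} discovered that holomorphic forms obstruct the motion of a zero-cycle within its rational equivalence class. The fibers of a map from a curve to $\PP^1$ are rationally equivalent, so such obstructions restrict the gonality of the curves on a variety.

Let $\gamma(g)$ be the least gonality of a curve on a very general abelian variety of dimension $g$. It does not depend on the polarization type. Since curves can be translated, it is also the covering gonality. Pirola \cite{P} proved that $\gamma(g)\geq 3$ for $g\geq 3$, and Alzati and Pirola \cite{AP} that $\gamma(g)\geq 4$ for $g\geq 4$. Answering a question of \cite{BDELU}, Voisin \cite{V1} showed that $\gamma(g)$ grows at least logarithmically. She conjectured a linear bound, which Martin established.

\begin{theorem}[Martin \cite{Ma}]
If $k\geq 3$ and $g\geq 2k-2$, then $\gamma(g)\geq k+1$.
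\end{theorem}

To our knowledge, all lower bounds for $\gamma(g)$ in the literature are at most linear; see \cite{CMNP} and the survey \cite{CM} for related results. Engel and Schreieder \cite{ES} recently bounded the degree of curves from below by an exponential function of $g$. This does not bound their gonality, because curves of fixed gonality have unbounded degree. Our main result is the following.

\begin{theorem}\label{main}
For all sufficiently large $g$, every curve on a very general complex abelian variety of dimension $g$ has gonality greater than $10^{-4}g^{9/4}$.
\end{theorem}

The arguments of \cite{P,AP,V1,Ma} specialize the abelian variety to a product up to isogeny and project to one factor. The moduli of the other factor then make the cycles move, until they have more parameters than Mumford's theorem allows. There are only $g(g+1)/2$ moduli, so such a count cannot go beyond a quadratic bound. We reach that order in Corollary \ref{quadratic}, as a preliminary step. To go further, we use the same parameters many times.

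Here is a sketch of the proof. Take a curve of minimal gonality $k$ on $A$, and let $A$ degenerate to a semi-abelian variety with abelian part $B$. The pencil degenerates to a cover of a tree of lines. If $\gamma$ grows slowly, a component which maps nontrivially to $B$ carries almost all of the $k$ sheets. The other sheets over the same line are contracted to points of $B$, which we call \emph{spare}. Passing to this component subtracts the spare points from the class $\beta$ of a fiber. We prove two facts about this process.
\begin{itemize}
\item In a suitable degeneration of toric rank $O(\log k)$, the class $\beta$ is a combination of the spare points of two components. Short relations between zero-cycles give identities between quadratic forms, and a sum of squares has no cancellation. So once $R$ independent points have been subtracted from $\beta$, \emph{each} further degeneration of this kind removes about $R/2$ sheets.
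\item If $k$ is small compared to $\Delta^3$, one can produce on the order of $\Delta^2$ independent spare points while lowering the dimension by $O(\Delta)$.
\end{itemize}
For $\Delta\approx g^{3/4}$ these facts force a loss of the order of $g^2$ sheets within $O(\Delta)$ dimensions, which gives the exponent $9/4$.

Several ingredients have precedents. Proposition \ref{AS} follows the method used for the rank of the Betti map in \cite{ACZ,G}. Proposition \ref{formal} is a Mumford-type argument. The closest earlier result is due to Voisin \cite{V2}, who combined infinitesimal invariants with an Ax--Schanuel theorem to treat the relation $D^2=0$. Dual graphs of degenerating curves are used to study curve classes in \cite{EGS,ES}, and the link between gonality and tree decompositions comes from \cite{DG}. Lemma \ref{hecke} is a form of Pirola's specialization and projection.

Section \ref{prelim} treats short relations between zero-cycles. Section \ref{degen} studies degenerations of pencils. Section \ref{proof} produces the spare points and proves Theorem \ref{main}. Section \ref{further} records consequences and the limits of the method.

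\section{Preliminaries}\label{prelim}

\subsection{Notation}
Base fields are algebraically closed of characteristic zero. Any finite collection of varieties, points and relations is defined over the algebraic closure of a finitely generated field. We pass freely between such a field and larger ones. For an abelian variety $A$ over $\kappa$ we put $A_\Q=A(\kappa)\otimes\Q$. Spans and linear independence of points refer to $A_\Q$. If $A$ is principally polarized and $e\in A(\kappa)$, then $L_e\in\mathrm{Pic}^0(A)$ is the corresponding line bundle.

Let $\fA\to\mathbf A_n$ be the universal principally polarized abelian $n$-fold with a level structure, and let $\fA^j$ be its $j$-th fiber power. We call $(A,e_1,\dots,e_j)$ \emph{generic} if it maps to the generic point of $\fA^j$ over $\Q$. For $j=0$, this holds for a very general complex $A$. Over $\C$, we write $\tau$ for the period matrix and $\zeta=\theta+\tau\theta'$ for the coordinates on $\C^n$. The real vectors $\theta,\theta'$ are the Betti coordinates.

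\begin{definition}
A pencil of degree $k$ on $A$ consists of a smooth connected projective curve $C$, a nonconstant morphism $c:C\to A$, and a morphism $\pi:C\to\PP^1$ of degree $k$.
\end{definition}

The least degree of a pencil is an isogeny invariant. For generic $A$ of dimension $n$ it equals $\gamma(n)$.

\begin{definition}
Let $E\subset A_\Q$ be a finite-dimensional subspace. We let $Z(A,E)$ be the $\Q$-vector space generated by symbols $[p]$, $p\in A_\Q/E$, modulo the relations
$$\sum_{p\in C'}\ord_p(f)\,[c'(p)]=0.$$
Here $c':C'\to A$ is a morphism from a smooth projective curve, $e\in A(\kappa)$ has its class in $E$, and $f$ is a nonzero rational section of $c'^*L_e$.
\end{definition}

All fibers of a pencil have the same class in $Z(A,E)$. We denote it by $\beta$.

\subsection{A consequence of the Ax--Schanuel theorem}
Let $u:\mathbb H_n\times\C^{nN}\to\fA^N$ be the uniformization. We use the following case of \cite[Theorem 1.1]{G}.

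\begin{theorem}[Gao]\label{gao}
Let $X\subset\fA^N$ and $Y\subset\mathbb H_n\times\C^{nN}$ be irreducible algebraic subvarieties, and let $U$ be an irreducible component of $Y\cap u^{-1}(X)$. If $u(U)$ lies in no proper bi-algebraic subvariety, then $\dim U\leq\dim Y-\operatorname{codim}X$.
\end{theorem}

A bi-algebraic subvariety of $\fA^N$ projects to a bi-algebraic subvariety of $\mathbf A_n$. If this projection has positive dimension and contains a Hodge generic point, it is all of $\mathbf A_n$. The subvariety is then a torsion translate of an abelian subscheme (see \cite{ACZ,G}).

\begin{proposition}\label{AS}
Let $S$ be a complex variety, \'etale over $\fA^j$, with tautological sections $e_1,\dots,e_j$. Let $x_1,\dots,x_\rho$ be further sections, such that all $j+\rho$ sections are independent. Suppose that $n-\delta\geq2$ and $2\rho<\delta(\delta+1)/2$. Foliate $S$ locally by fixing the first $n-\delta$ rows of $\tau$ and the Betti coordinates of the $e_i$. Then, at some point of some leaf, the $2\rho$ functions $\zeta_1(x_i),\zeta_2(x_i)$ have independent differentials along the leaf.
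\end{proposition}

\begin{proof}
The leaves are complex manifolds of dimension $N_0=\delta(\delta+1)/2$, with the remaining entries of $\tau$ as coordinates. Choose a Hodge generic point of $S$ at which the sections are independent. Let $U_0$ be a component through this point of the fiber of our $2\rho$ functions on its leaf. It has positive dimension.

Let $X$ be the closure of the image of $S$ in $\fA^{j+\rho}$. It has codimension $n\rho$. The conditions defining $U_0$ cut out an affine linear subvariety $Y$ of dimension $N_0+(n-2)\rho$. By the description above, no proper bi-algebraic subvariety contains the image of $U_0$. Theorem \ref{gao} gives $\dim U_0\leq N_0-2\rho$. Hence the functions have generic rank $2\rho$ on the leaf.
\end{proof}

To apply this to objects defined on a generic $(A,e_1,\dots,e_j)$, we spread them out over a complex variety dominating $\fA^j$. We then restrict to a subvariety which passes through a very general point and is generically finite and dominant over $\fA^j$, and we shrink it. This preserves the independence of the sections.

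\subsection{Short relations between zero-cycles}

\begin{proposition}\label{formal}
Let $A$ be generic of dimension $n\geq15$, and let $E\subset M\subset A_\Q$ be subspaces with $\dim M\leq n^2/5$. If $\sum a_p[p]=0$ in $Z(A,E)$, with all $p\in M$, then $\sum a_p\,p^2=0$ in $\Sym^2(M/E)$.
\end{proposition}

\begin{proof}
Spread out the points, together with the curves and sections which give the relation. Apply Proposition \ref{AS} with $j=0$ and $\delta=n-2$ to a basis of $M$ extending a basis of $E$. Over the resulting leaf $\mathcal L$, the forms $d\zeta_1,d\zeta_2$ have constant periods. They are therefore well defined on the total space of the abelian scheme. Put $\eta=d\zeta_1\wedge d\zeta_2$.

Consider one of the families of curves $\mathcal C\to\mathcal L$, with its section $f$ of $L_e$. The Poincar\'e bundle has a metric whose curvature is a constant multiple of the symplectic pairing between the differentials of the Betti coordinates of the two factors. The fiber integral of $\log\|f\|\,\eta$ vanishes for reasons of type. The Poincar\'e--Lelong formula thus gives, up to a constant factor,
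\begin{equation}\label{PL}
\sum_p\ord_p(f)\,p^*\eta=\sum_a\big(\alpha_a\wedge d\theta'_a(e)-\alpha'_a\wedge d\theta_a(e)\big),
\end{equation}
where $\alpha_a=\int_{\mathcal C/\mathcal L}\eta\wedge d\theta_a$ and $\alpha'_a=\int_{\mathcal C/\mathcal L}\eta\wedge d\theta'_a$ are closed $1$-forms on $\mathcal L$.

The entries of $d\theta+\tau\,d\theta'=d\zeta-d\tau\,\theta'$ have type $(1,0)$, and a $(3,0)$-form has zero fiber integral. Hence $\alpha=-\tau\alpha'$. Differentiating, we get $\sum_{b>2}d\tau_{ab}\wedge\alpha'_b=0$ for each $a>2$. By Cartan's lemma, every $\alpha'_b$ with $b>2$ lies in the span of $d\tau_{a3},\dots,d\tau_{an}$. These spans have zero intersection for three distinct values of $a$. So $\alpha'_b=0$ for $b>2$, and the right side of \eqref{PL} equals
$$-\alpha'_1\wedge d\zeta_1(e)-\alpha'_2\wedge d\zeta_2(e).$$

At the point given by Proposition \ref{AS}, restrict to the tangent vectors killed by $d\zeta_1(e)$ and $d\zeta_2(e)$ for all $e\in E$. On this subspace, $p^*\eta$ depends only on $p$ modulo $E$, and \eqref{PL} vanishes. Hence $\sum a_p\,p^*\eta=0$ there. Write $\sum a_p\,p^2=\sum g_{il}x_ix_l$ in the chosen basis of $M/E$, with $(g_{il})$ symmetric. We obtain $\sum g_{il}\,d\zeta_1(x_i)\wedge d\zeta_2(x_l)=0$. These covectors are independent on our subspace, so all $g_{il}$ vanish.
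\end{proof}

We will often use the following fact: if all $a_p$ are positive, the image of the symmetric tensor $\sum a_p\,p^2$ is the span of the points $p$.

\begin{corollary}\label{quadratic}
For $n\geq15$ we have $\gamma(n)>n^2/10$.
\end{corollary}

\begin{proof}
Otherwise Proposition \ref{formal} applies, with $E=0$, to the difference of any two fibers of a minimal pencil over $\C$. All fibers then span the same subspace of $A_\Q$. So $c(C)$ is countable, which is absurd.
\end{proof}

\section{Degeneration and tropicalization}\label{degen}

\subsection{Setup}
Let $A$ be generic of dimension $n$ over $\kappa$. Let $\mathbb K\supset\kappa$ be complete for a real valuation, with residue field $\kappa'$ of characteristic zero. The Raynaud uniformization \cite{BL} writes $A_{\mathbb K}=G/\Lambda$. Here $\Lambda=\Z^w$, and $G$ is an extension of an abelian variety with good reduction $B$ by a torus of rank $w$. Valuation and reduction give homomorphisms
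$$z:G(\mathbb K)\to\R^w,\qquad b:G(\mathbb K)\to B(\kappa').$$
For $\lambda\in\Lambda$ we have $z(\lambda)=Q\lambda$ and $b(\lambda)=\sum\lambda_ie'_i$, with $Q$ symmetric and positive definite. We apply $z$ and $b$ to points of $A$ by choosing lifts.

We call this a \emph{degeneration of rank $w$} if $0<w<n$ and $(B,e'_1,\dots,e'_w)$ is generic. Given $E\subset A_\Q$, we let $E'\subset B_\Q$ be the span of $b(E)$ and the $e'_i$.

Consider a pencil of degree $k$ on $A$. Mark finitely many values in $\PP^1$, including the branch values. Let $T$ be their convex hull in the Berkovich line, with its infinite ends truncated, and let $\Gamma=\pi^{-1}(T)$. This is a skeleton of $C$. The points of $C$ over marked values correspond to leaves of $\Gamma$. We speak of \emph{nodes} of $T$ and \emph{vertices} of $\Gamma$. The following facts are standard; see \cite{ABBR,BPR,BR} and \cite[\S6]{BL}.

\begin{itemize}
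\item[(D1)] Each vertex $x$ carries a curve $C_x$ over $\kappa'$, with a map $C_x\to\PP^1$ of degree $d_x$. These degrees add up to $k$ over each node. The edges at $x$ over a given edge of $T$ correspond to the points of one fiber of this map. The ramification index $d_\varepsilon$ of an edge $\varepsilon$ is the same at both ends, and the lengths satisfy $\ell(\pi(\varepsilon))=d_\varepsilon\ell(\varepsilon)$.
\item[(D2)] Let $\widetilde\Gamma\to\Gamma$ be the $\Lambda$-cover induced by $G\to A$. We have an equivariant map $z:\widetilde\Gamma\to\R^w$, with a slope $u_\varepsilon\in\Z^w$ on each oriented edge. For each vertex of $\widetilde\Gamma$ we have a morphism $b:C_x\to B$. These morphisms take the same value $b(\varepsilon)$ at the two ends of an edge.
\item[(D3)] Let $f$ be a rational section of $c^*L_e$, with zeros and poles over marked values. A lift of $e$ determines a metric on the pullback of $L_e$ to $G$. The function $\varphi=-\log\|f\|$ has integer slopes on $\widetilde\Gamma$, and $\varphi(x+\lambda)=\varphi(x)\pm\langle\lambda,z(e)\rangle$. Its outgoing slopes at a vertex $x$ form the divisor of a rational section of $b^*L_{b(e)}$ on $C_x$. At the leaf corresponding to $p$, one counts $\ord_p(f)$ as an additional outgoing slope. Up to sign, the coordinates of $z$ are the case $f=1$, with $e=0$ lifted to the basis vectors of $\Lambda$.
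\end{itemize}

A function is \emph{harmonic} at a vertex if its outgoing slopes add up to zero. A vertex $x$ is \emph{large} if $b$ is nonconstant on $C_x$. It then carries a pencil on $B$. Since $c(C)$ generates $A$, there is a large vertex, and $H_1(\Gamma,\Z)\to\Lambda$ has finite cokernel. Degenerations exist by Proposition \ref{exist} below, so $\gamma$ is non-decreasing.

A \emph{cluster} is a connected component of the complement in $\Gamma$ of the large vertices. The map $b$ is constant on each component of the preimage of a cluster in $\widetilde\Gamma$. As the $e'_i$ are independent, this component maps homeomorphically to the cluster. We call the value of $b$ in $B_\Q/E'$ the \emph{position} of the cluster.

If we sum the relations given by (D3) over all vertices, the edges cancel. This applies to any curve mapping to $A$, so $[p]\mapsto[b(p)]$ defines a specialization map $Z(A,E)\to Z(B,E')$. We still write $\beta$ for the image of $\beta$. Let $\beta_x$ be the class of a fiber of $C_x\to\PP^1$. By (D1), we have $\beta=\sum_{\pi(x)=t}\beta_x$ for every node $t$.

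In our applications every large vertex will have degree greater than $k/2$. There is then at most one large vertex $v$ over a node $t$. If there is one, we call $t$ a \emph{large node}, and we call the other vertices over $t$ \emph{spare}. Their positions are the \emph{spare points} of $v$, and
\begin{equation}\label{drop}
\beta_v=\beta-\sum_{x\text{ spare over }t}d_x[b(x)].
\end{equation}

\subsection{A conservation law}

\begin{lemma}\label{conserve}
Suppose that all large vertices have degree greater than $k/2$. Let $\Phi=(\varphi_1,\dots,\varphi_N)$ be a vector of functions attached to sections $f_i$ as in \textup{(D3)}, where the points $e$ lie in $E$. Let $P\subset\R^N$ be the $\Q$-span of the periods of $\Phi$. For a large node $t$ with large vertex $v$, put
$$\mathcal R(t)=\Phi(v)\otimes\beta+\sum_{x\text{ spare over }t}d_x\big(\Phi(x)-\Phi(v)\big)\otimes[b(x)]\ \in\ (\R^N/P)\otimes_\Q Z(B,E').$$
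Fix a fiber $F$ of $\pi$. Then $\mathcal R(t)-\mathcal R(t')$ is a combination, with coefficients in $\R^N/P$, of the classes $[b(p)]$ of the zeros and poles $p\notin F$ of the $f_i$.
\end{lemma}

\begin{proof}
By \eqref{drop}, $\mathcal R(t)=\sum_{\pi(x)=t}\Phi(x)\otimes\beta_x$, and this expression makes sense for every node. By (D1), its increment along an edge of $T$ of length $L$ is $\sum_\varepsilon L\Phi'_\varepsilon\otimes[b(\varepsilon)]$. Here $\varepsilon$ runs over the edges above the given one, and $\Phi'_\varepsilon\in\Z^N$ is the slope. Now sum the relations (D3) over all vertices on the side of this edge which does not contain $F$. This expresses $\sum_\varepsilon\Phi'_\varepsilon\otimes[b(\varepsilon)]$ in terms of the zeros and poles on that side.
\end{proof}

\subsection{Steep degenerations}
Let $\mathbf R\supset\R$ be an ordered field. An element is $O(D)$ if its absolute value is at most an integer multiple of $D$. It is $o(D)$ if its absolute value is less than $D/N$ for every positive integer $N$. An element which is $O(1)$ has a real standard part.

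\begin{definition}
A symmetric matrix $Q=(q_{il})$ over $\mathbf R$ is lexicographic if its diagonal entries $D_l$ are positive, $D_{l+1}=o(D_l)$, and
$$q_{il}=(U_{il}+o(1))D_l\qquad(i<l),$$
where for each $l$ the real numbers $1,U_{1l},\dots,U_{l-1,l}$ are independent over $\Q$.

A degeneration is steep for a given pencil if the edges of $\Gamma$ and $T$ can be given new positive lengths in some $\mathbf R$, with $\ell(\pi(\varepsilon))=d_\varepsilon\ell(\varepsilon)$, so that the slopes $u_\varepsilon$ integrate to a map $z:\widetilde\Gamma\to\mathbf R^w$ with a lexicographic period matrix.
\end{definition}

For $\Phi=z$, the proof of Lemma \ref{conserve} applies unchanged to the new lengths.

Recall that a tree decomposition of a graph is a family of sets of vertices, called bags, indexed by a tree. The two ends of each edge lie in a common bag, and the bags containing any given vertex form a nonempty subtree.

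\begin{lemma}\label{network}
Let $Q$ be lexicographic of size $w$. Let $\mathcal N$ be a finite connected graph with at least one edge and with positive lengths in $\mathbf R$. Let $z:\mathcal N\to\mathbf R^w$ have a nonzero integral slope on each edge. Suppose that $z$ is harmonic except at certain vertices, the anchors, which map to $Q\cdot\Q^w$. If $\mathcal N$ has a tree decomposition with bags of size at most $K$, where $3\leq K<2^j$, then $w\leq3j+1$.
\end{lemma}

\begin{proof}
Suppose that $w\geq3j+2$. We bisect every edge, which preserves the hypotheses.

\emph{Cores and branches.} Let $1\leq l<w$. An \emph{$l$-core} is a component, containing an anchor, of the graph formed by all vertices and the edges of length $O(D_{l+1})$. An \emph{$l$-branch} is a component of the complement of the $l$-cores. The anchors $Qx$ in one $l$-core have the same first $l$ coordinates $(x_1,\dots,x_l)$. We call this vector the \emph{label} of the core. On a core with label $x\in\Q^l$, we have $z=Q(x,0)+O(D_{l+1})$.

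By the maximum principle, $z_{l+1}=O(D_{l+1})$ on $\mathcal N$. So $z_{l+1}$ has slope zero on all longer edges, and it is constant on each $l$-branch $\mathfrak b$. Let $h(\mathfrak b)$ be the standard part of $z_{l+1}/D_{l+1}$ on $\mathfrak b$, and put $U=(U_{1,l+1},\dots,U_{l,l+1})$. We say that a label $x$ is \emph{matched} with $\mathfrak b$ if $h(\mathfrak b)-U\cdot x\in\Q$. Each branch is matched with at most one label.

\emph{From $l$ to $l+1$.} Let $l\leq w-2$, and let $X$ be an $l$-core with label $x$. An $l$-branch which ends directly on an $(l+1)$-core inside $X$ is matched with $x$. Let $P$ be a component of the complement in $X$ of its $(l+1)$-cores. It is attached to at least one of these cores. There are two cases.

(i) \emph{The cores attached to $P$ all have the same label.} The $l$-branches contribute no slope of $z_{l+1}$. By the maximum principle, $z_{l+1}$ is constant on $P$ up to $O(D_{l+2})$. Thus every $l$-branch ending on $P$ is matched with $x$. At least one branch ends on $P$. Otherwise all of $z$ would be constant on $P$ up to $O(D_{l+2})$, whereas the edges leaving an $(l+1)$-core are longer than this.

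(ii) \emph{At least two labels occur.} We claim that at least $l$ distinct $l$-branches end on $P$. Subtract $Q(x,0)$ from $z$. On a core with label $(x,a)$, the standard parts of $z_i/D_{l+1}$ for $i\leq l$ and of $z_{l+1}/D_{l+1}$ are then $aU_i$ and $a$. Summation by parts shows that the standard part $m$ of $\sum_{\varepsilon\subset P}\ell(\varepsilon)u_{\varepsilon,l+1}^2/D_{l+1}$ is rational. It is positive because two values of $a$ occur. Green's identity for $z_i$ and $z_{l+1}$ on $P$ gives
$$mU_i\equiv\pm\sum_\varepsilon u_{\varepsilon,i}\big(h(\mathfrak b_\varepsilon)-U\cdot x\big)\pmod{\Q}\qquad(i\leq l),$$
where $\varepsilon$ runs over the ends of $l$-branches $\mathfrak b_\varepsilon$ on $P$. The $U_i$ are independent modulo $\Q$, so the claim follows.

In particular, every $(l+1)$-branch contains an $l$-branch. If an $l$-branch is attached to a core with an unmatched label $x$, we are in case (ii). The $(l+1)$-branch containing it is then attached to two labels extending $x$. A matched label gives at least one extension. A $1$-branch is attached to at least two labels, by the maximum principle. By induction, every $l$-branch is attached to at least $2^{l-1}+1$ labels.

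\emph{Use of the tree decomposition.} Put $d=2j+1$, and root the decomposition. The bags meeting a given $d$-branch form a subtree, which has a top bag. Choose a $d$-branch $\mathfrak b_0$ whose top bag $\Sigma$ is as far from the root as possible. Let $Y$ be the union of $\Sigma$ and the bags below it. Then $Y$ contains the vertices of $\mathfrak b_0$ and all neighbors of vertices of $Y\setminus\Sigma$. Every $d$-branch meeting $Y$ meets $\Sigma$. The same holds for $l$-branches with $l\geq d$, since they are connected and contain $d$-branches. So at most $K$ branches of each such level meet $Y$.

An edge leaving a core ends at the midpoint of an original edge. Hence at most $2K$ of the $d$-cores meet $\Sigma$ or are adjacent to it. At most $jK$ labels in $\Q^d$ are truncations of labels matched with an $l$-branch meeting $Y$, where $d\leq l<d+j$. Since $2^{d-1}>(j+2)K$, some $d$-core $X$ attached to $\mathfrak b_0$ avoids both sets of exceptions. It lies in $Y\setminus\Sigma$.

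For $d\leq l<d+j$, no $l$-branch attached to an $l$-core inside $X$ is matched with its label. So every $(l+1)$-branch attached to an $(l+1)$-core inside $X$ contains a component $P\subset X$ as in (ii). It therefore contains two $l$-branches attached to an $l$-core inside $X$. Starting from a branch attached to a $(d+j)$-core in $X$, we find $2^j>K$ distinct $d$-branches meeting $Y$. This is a contradiction.
\end{proof}

\begin{proposition}\label{steep}
Consider a steep degeneration of rank $w\geq3\log_2k+11$ in which all large vertices have degree greater than $k/2$.
\begin{enumerate}
\item There are two large vertices such that $\beta$ is a linear combination, in $Z(B,E')$, of the classes of their spare points.
\item There are a large vertex $v$, a fiber $F$ of $C_v\to\PP^1$, and nonzero rational sections $f_i$ of $b^*L_{e'_i}$ on $C_v$ for $1\leq i\leq w$, with the following property. Every zero or pole of an $f_i$ outside $F$ maps to the span of $E'$ and the spare points of $v$.
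\end{enumerate}
\end{proposition}

\begin{proof}
We use the lexicographic lengths. Suppose that the large vertices attached to a cluster have values of $z$ congruent modulo $Q\cdot\Q^w$. We claim that $z$ is constant on the cluster. Lift the cluster to $\widetilde\Gamma$, translate $z$, and make each end at a large vertex into a separate anchor. The vertices of the cluster over the two ends of an edge of $T$ form a bag of size at most $2k$. Each anchor can be added in a bag of its own. We get a tree decomposition with $K=2k+1$. Delete the edges of slope zero and apply Lemma \ref{network}, with $j=\lfloor\log_2k\rfloor+3$, to any component which still has an edge. This proves the claim.

Some slope of $z$ is nonzero, because $H_1(\Gamma,\Z)\to\Lambda$ is nonzero. So there are large vertices $v,v'$ with $z(v)-z(v')\notin Q\cdot\Q^w$. For $\Phi=z$ there are no zeros or poles, and $\mathcal R(t)$ is constant by Lemma \ref{conserve}. Applying a linear form on $\mathbf R^w/Q\cdot\Q^w$ which is nonzero on $z(v)-z(v')$ gives (1).

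For (2), choose a large node $t$ such that all other large nodes lie in one direction from $t$. Let $v$ be its large vertex, and let $F$ be the fiber in this direction. By (D3), the slopes of $\pm z_i$ at $v$ form the divisor of a section $f_i$. An edge at $v$ with nonzero slope belongs, by the claim, to a cluster attached to a second large vertex. If the edge does not correspond to a point of $F$, this cluster must pass through a spare vertex over $t$.
\end{proof}

\subsection{Existence of degenerations}
Independent points can become dependent under specialization. The following stronger property can be preserved.

\begin{definition}
Points $x_1,\dots,x_r\in A(\kappa)$ are $d$-free if $A$ is defined over a subfield $\kappa_0$, and there are invariant $1$-forms $\omega_1,\dots,\omega_d$ over $\kappa_0$, such that the $dr$ elements $x_i^*\omega_a\in\Omega_{\kappa/\kappa_0}$ are independent over $\kappa$.
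\end{definition}

Since $x\mapsto x^*\omega$ is additive, $1$-free points are independent in $A_\Q$.

\begin{proposition}\label{exist}
Consider a pencil on a generic $A$ of dimension $n$, and let $0<w<n$.
\begin{enumerate}
\item If $(A,e_1,\dots,e_j)$ is generic, there is a steep degeneration of rank $w$ such that $(B,b(e_1),\dots,b(e_j),e'_1,\dots,e'_w)$ is generic.
\item If $x_1,\dots,x_r$ are $1$-free, there is a steep degeneration of rank $w$ such that the $b(x_i)$ are $1$-free.
\item If $x_1,\dots,x_r$ are $2$-free, there is a degeneration of rank one, with $Q=(D)$, such that the $b(x_i)$ are $1$-free and $D,z(x_1),\dots,z(x_r)$ are independent over $\Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\kappa$ has finite transcendence degree over $\Q$. We treat steepness at the end. Fix a positive definite integral matrix $Q$ of size $w$. Over a small punctured disc, consider the family $A_\varpi$ with period matrix
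$$\tau=\tau_0+\frac{\log\varpi}{2\pi i}\begin{pmatrix}Q&0\\0&0\end{pmatrix},$$
where $\tau_0$ is very general. It defines a generic abelian variety over the field $\mathcal M$ of meromorphic germs in $\varpi$. The $\varpi$-adic valuation gives a degeneration with matrix $Q$, and $\zeta_{w+1},\dots,\zeta_n$ are coordinates on $B$. For (1), embed $\kappa$ in $\overline{\mathcal M}$ so that $A$ becomes this family and the $e_i$ have constant, very general coordinates $\zeta$.

For (2) and (3), let $d=1$ and $d=2$ respectively. Enlarge $\kappa_0$ until the $x_i^*\omega_a$ form a basis of $\Omega_{\kappa/\kappa_0}$. Then $\kappa$ is algebraic over the function field of the locus $X\subset A^r$ of $(x_1,\dots,x_r)$ over $\kappa_0$, and $\dim X=dr$. Embed $\kappa_0$ in $\overline{\mathcal M}$ as above. After extracting a root of $\varpi$, we get a family $X_\varpi\subset A_\varpi^r$ with a semistable birational model $\mathcal X$ over the disc.

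For any holomorphic $1$-forms $\omega_1,\dots,\omega_d$ on $A_\varpi$, put $\eta=\bigwedge_{i,a}\mathrm{pr}_i^*\omega_a$. We claim that
\begin{equation}\label{norm}
\int_{X_\varpi}|\eta|^2=c_0\det\big(\langle\omega_a,\omega_b\rangle\big)^r,
\end{equation}
where $\langle\,,\rangle$ is the Hodge inner product, and $c_0>0$ depends neither on $\varpi$ nor on the forms. Indeed, the class of $X_\varpi$ is locally constant. It is invariant under $\mathrm{Sp}_{2n}(\R)$, because a very general $A_\varpi$ is Hodge generic. This group acts transitively on the pairs formed by a point of $\mathbb H_n$ and an orthonormal $d$-tuple of holomorphic forms. Finally, $c_0\neq0$ by freeness.

Take the form $d\zeta_n$ in case (2), and the forms $d\zeta_1,d\zeta_n$ in case (3). The integral \eqref{norm} is then comparable to $(\log1/|\varpi|)^h$, with $h=0$ and $h=r$ respectively. Now compute in local coordinates on $\mathcal X$, as in \cite{BJ}. Logarithmic growth forces $\eta$ to be a holomorphic section of the relative canonical bundle. The exponent $h$ is then the largest codimension, within the central fiber, of a stratum on which this section is not identically zero.

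Near a general point of such a stratum, write $\varpi=s_0\cdots s_h$. By the N\'eron mapping property and Hartogs' theorem, the $x_i$ lift to $G$ off the central fiber. Their projections to $B$ extend holomorphically, and their toric coordinates are units times monomials in the $s_\alpha$.

In case (2) the stratum is a component. The restriction of $\eta$ to it is $\bigwedge_ib(x_i)^*d\zeta_n$, so its divisorial valuation has the required property. In case (3) the residue of $\eta$ on the stratum is a nonzero constant times $\det(\mathsf A)\bigwedge_ib(x_i)^*d\zeta_n$. Here the rows of $\mathsf A$ are the exponents of $\varpi$ and of the $r$ toric coordinates. Both factors are therefore nonzero. We take a monomial valuation in the $s_\alpha$ with positive weights independent over $\Q$. In both cases we extend the valuation to $\kappa$.

It remains to obtain steepness in (1) and (2). Choose positive definite integral matrices $Q^{(\nu)}$ such that
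$$q^{(\nu)}_{l+1,l+1}/q^{(\nu)}_{ll}\to0,\qquad q^{(\nu)}_{il}/q^{(\nu)}_{ll}\to U_{il}\quad(i<l),$$
where the $U_{il}$ are very general. They lie in one Siegel set. Each gives a degeneration as above, and we mark only the branch values.

Only finitely many combinatorial types $(\widetilde\Gamma\to\Gamma\to T,d_\varepsilon,u_\varepsilon)$ occur. This is clear for $\Gamma\to T$ and the $d_\varepsilon$. The slopes and the cover are the maps of character groups induced by $\mathrm{Jac}(C)\to A$ and its dual \cite{BR}. Take a normal projective model of a finitely generated field of definition, over which $C$ has a stable model and $A$ a semi-abelian model. The homomorphisms extend, and the character groups form constructible sheaves \cite[Chapter I, \S2]{FC}. Looking at the centers of our valuations, we get finitely many types up to a change of basis of $\Lambda$. The matrix $Q$ is proportional to $\sum\ell(\varepsilon)u_\varepsilon u_\varepsilon^{t}$, so it lies in a rational polyhedral cone determined by the type. By reduction theory, only finitely many $\mathrm{GL}_w(\Z)$-translates of such a cone meet our Siegel set. This proves the finiteness.

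Infinitely many $\nu$ thus give the same type. An ultraproduct of their length functions has a lexicographic period matrix. Each of these degenerations is therefore steep.
\end{proof}

\section{Producing spare points and a proof of the main theorem}\label{proof}

\subsection{Step (I): Specialization and projection}

\begin{lemma}\label{hecke}
Let $(A,e_1,\dots,e_j)$ be generic of dimension $n$, let $E$ be the span of the $e_i$, and consider a pencil on $A$. Suppose that $n-\delta\geq3$ and $4r<\delta(\delta+1)/2$. One can specialize these objects, along with any given finite collection of points, sections and relations, so that the following hold.
\begin{enumerate}
\item There is a surjection $q:A\to A_1$, with $A_1$ generic of dimension $n-\delta$, and $(C,q\circ c,\pi)$ is a pencil of the original degree.
\item A positive power of $L_{e_i}$ equals $q^*L_{y_i}$, where $y_i$ is a nonzero rational multiple of $q(e_i)$.
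\item There are $r$ pairs $a_i,a_i'\in C$, each within a fiber of $\pi$, such that the points $y_1,\dots,y_j$ and the $2r$ points $q(c(a_i)),q(c(a'_i))$ are together $2$-free.
\end{enumerate}
In particular, the given relations in $Z(A,E)$ yield relations in $Z(A_1,q(E))$.
\end{lemma}

\begin{proof}
The geometric generic fiber of $\pi$ contains two points whose images are independent modulo $A(\kappa)$. Otherwise the images would span a line modulo constants, on which the Galois group acts through $\pm1$. A trace would then give a pencil of degree at most $2$, contrary to \cite{P}. Choose such pairs $a_i,a_i'$ over $r$ algebraically independent values. The $e_i$, $c(a_i)$ and $c(a'_i)$ are independent. Spread everything out over $S$, and apply Proposition \ref{AS} with $\rho=2r$.

The conclusion of that proposition concerns a point of $S$, a space $W$ of $1$-forms of dimension $n-\delta$, and two forms in $W$. It is an open condition on these data in the classical topology. Rational symplectic subspaces are dense among real ones, and torsion points are dense. So we may assume that $W$ is pulled back from a very general quotient $q:A\to A_1$, and that a multiple of each $e_i$ lies in the image of the dual map $q^\dagger:A_1\to A$. After an isogeny, $A_1$ is principally polarized.

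Restrict to the component $S'$, through this point, of the locus where $q$ and the conditions on the $e_i$ persist with $A_1$ fixed. We specialize to the generic point of $S'$. Then (1) holds because $C$ still generates $A$. Statement (2) holds because $q^*L_y=L_{q^\dagger(y)}$ and $qq^\dagger$ is multiplication by a positive integer.

The tangent space to $S'$ is the sum of $(\mathrm{Lie}\,A_1)^j$ and the tangent space to the leaf. The pullbacks of our two forms by the $y_i$ are independent on the first summand and vanish on the second. Their pullbacks by the other $2r$ points are independent on the second summand. This proves (3), with $\kappa_0=\C$. The last assertion follows from (2), by replacing each rational section with a power.
\end{proof}

\subsection{Step (II): A rank bound}
The next proposition shows that the points of a fiber which separate in a degeneration are essentially controlled by spare points.

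\begin{proposition}\label{rank}
Consider a pencil of degree $k$ on a generic $A$, and subspaces $E\subset M\subset A_\Q$. Assume the following.
\begin{itemize}
\item In $Z(A,E)$, the class $\beta$ is a combination of classes of points of $M$.
\item There are points $y_1,\dots,y_w$ with classes in $E$, where $w\geq2$, and nonzero rational sections $f_i$ of $c^*L_{y_i}$ whose zeros and poles outside one fiber $F$ map to $M$.
\end{itemize}
Consider a degeneration of rank one, with $Q=(D)$, such that $D,z(y_1),\dots,z(y_w)$ are independent over $\Q$. Assume that all large vertices have degree at least $k-s>k/2$, that $\dim B\geq15$, and that $\dim M+2s+1\leq(\dim B)^2/5$. Fix a large vertex $v_0$, and let $M_0$ be the span of $E'$, $b(M)$ and the spare points of $v_0$.

Then there is a subspace $N\subset B_\Q$ of dimension at most $k/w$ with the following property. If $a,a'\in C$ lie over the same marked value and $z(a)-z(a')\notin\Q D$, then $b(a)$ or $b(a')$ lies in $M_0+N$.
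\end{proposition}

\begin{proof}
We mark $\pi(F)$ and the values under all zeros and poles. Let $t_\infty$ be the leaf of $T$ corresponding to $F$. Put $\Phi=(\varphi_1,\dots,\varphi_w,z)$, with $\varphi_i=-\log\|f_i\|$. Its period is $\lambda=(q_1,\dots,q_w,D)$, where $q_i=\pm z(y_i)$. We fix a lift of each cluster, so that $\Phi$ is single-valued on it.

Let $V\subset B_\Q/M_0$ be the span of the positions of all clusters. For a rational quadratic form $\Theta$ on $V$, we write $\Theta(x)$ and $\Theta(\varepsilon)$ for its value on the position of the cluster containing $x$ or $\varepsilon$. Compare a large node $t$, having large vertex $v$, with $\pi(v_0)$ by Lemma \ref{conserve}. Apart from the spare points of $v$, the resulting relation involves only points of $M_0$. We apply Proposition \ref{formal} to each of its coordinates over $\Q$ and get
\begin{equation}\label{star}
\sum_{x\text{ spare over }t}d_x\Theta(x)\big(\Phi(x)-\Phi(v)\big)\in\Q\lambda.
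\end{equation}

\emph{The center of mass.} A \emph{region} is a component of the complement of the large nodes in $T$. On a region, put
$$W_\Theta=\sum_{\pi(x)=t}d_x\Theta(x),\qquad H_\Theta(t)=\sum_{\pi(x)=t}d_x\Theta(x)\Phi(x).$$
The number $W_\Theta$ is constant on the region. The function $H_\Theta$ has rational slopes $\sum\Theta(\varepsilon)\Phi'_\varepsilon$. It is harmonic except at $t_\infty$, since the other zeros and poles have position zero in $V$. Its last coordinate is harmonic at $t_\infty$ too. By \eqref{star}, its limit at a boundary node $\pi(v)$ lies in $W_\Theta\Phi(v)+\Q\lambda$.

Fix a positive definite $\Theta_0$, and consider a region with $W_{\Theta_0}>0$. The function
$$J=H_\Theta-(W_\Theta/W_{\Theta_0})H_{\Theta_0}$$
has boundary values in $\Q\lambda$. We claim that its last coordinate is constant.

Root the closed region at $t_\infty$ if it contains this leaf, and otherwise at a boundary node. Hanging subtrees without boundary nodes have slope zero, and we discard them. We prove the following by induction toward the root. The boundary values below a given edge all equal one vector $m\lambda$, and the value of $J$ at the upper end of the edge is $m\lambda+Lu$, where $L>0$ and $u$ is the slope of the edge toward the root.

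At a node where several edges arrive, we have $J=m_i\lambda+L_iu_i$ for each of them. The coordinates of $L_1u_1-L_2u_2$ span a $\Q$-vector space of dimension at most $2$. Those of $\lambda$ span a space of dimension $w+1\geq3$. So the $m_i$ are all equal, and so are the $L_iu_i$. The slope of the next edge is $u=\sum u_i$, and $L_1u_1=(\sum L_i^{-1})^{-1}u$. This completes the induction. The same comparison applies at the root if it is a boundary node. Hence all boundary values agree, and the claim follows from the maximum principle.

On each region with $W_{\Theta_0}>0$, let $\bar z$ be the last coordinate of $H_{\Theta_0}/W_{\Theta_0}$. As $T$ is a tree, we can add constants in $\Q D$ so that these functions agree at common boundary nodes. On the clusters with nonzero position in $V$, put $\xi=z-\bar z\circ\pi$. This continuous function has rational slopes and the following properties.
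\begin{itemize}
\item[(a)] It is harmonic away from the spare vertices, and its limits at large vertices lie in $\Q D$.
\item[(b)] Over each oriented edge of $T$, we have $\sum\Theta(\varepsilon)\xi'_\varepsilon=0$ for every $\Theta$. This is the claim just proved.
\item[(c)] At a spare vertex $x$ over $t$, its outgoing slopes add up to $d_x\mu_t$, where $\mu_t\in\Q$ depends only on $t$.
\end{itemize}

\emph{Green's identity.} Consider the sum
$$I_\Theta=\sum_\varepsilon\Theta(\varepsilon)\,\ell(\varepsilon)\,\xi'_\varepsilon\,\Phi'_\varepsilon\in\R^{w+1}$$
over the edges of these clusters. First write $\ell(\varepsilon)\Phi'_\varepsilon$ as a difference of values of $\Phi$. By (a), only the ends of edges over large nodes contribute. By (b), we may replace $\Phi$ by $\Phi-\Phi(v)$ over the node $\pi(v)$. The ends at $v$ then contribute elements of $\Q\lambda$. So do the spare vertices taken together, by (c) and \eqref{star}. Thus $I_\Theta=m(\Theta)\lambda$ with $m(\Theta)\in\Q$.

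We regard the linear form $m$ as an element of $\Sym^2V$. The last coordinate of $I_\Theta$, together with (b), gives
\begin{equation}\label{energy}
m=\frac1D\sum_\varepsilon\ell(\varepsilon)(\xi'_\varepsilon)^2\,b(\varepsilon)^2 .
\end{equation}

Next write $\ell(\varepsilon)\xi'_\varepsilon$ as a difference of values of $\xi$. The ends at large vertices contribute elements of $\Q^{w+1}D$. The only other contributions come from $F$. Hence
$$m(\Theta)q_i\equiv\sum_{p\in F}\Theta(p)\ord_p(f_i)\,\xi(p)\pmod{\Q D},$$
where points with position zero are omitted. Choose $\Q$-linear forms $h_l:\R\to\Q$ with $h_l(q_i)=\delta_{il}$ and $h_l(D)=0$. We obtain
$$\delta_{il}\,m=\sum_{p\in F}\ord_p(f_i)\,h_l(\xi(p))\ b(p)\otimes b(p)\qquad(1\leq i,l\leq w).$$
This writes $\mathrm{Id}_w\otimes m\in(\Q^w\otimes V)^{\otimes2}$ as a sum of at most $k$ tensors of rank one. So $m$ has rank at most $k/w$.

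Let $N$ be a lift of the image of $m$. By \eqref{energy}, $\xi$ is constant on every cluster whose position is not in $M_0+N$. This constant lies in $\Q D$, because every cluster is attached to a large vertex. If neither $b(a)$ nor $b(a')$ lies in $M_0+N$, then $z(a)-z(a')=\xi(a)-\xi(a')\in\Q D$.
\end{proof}

\subsection{Step (III): Final argument}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g$ be large, and suppose that $\gamma(g)\leq10^{-4}g^{9/4}$. Put
$$\Delta=\lceil g^{3/4}\rceil,\qquad w_0=\lceil7\log_2g\rceil+11,\qquad\sigma=\frac{5w_0\gamma(g)}g,\qquad s=\frac{20\Delta\gamma(g)}g.$$
Since $\gamma$ is non-decreasing, we have $\sum_{g/2<n\leq g}(\gamma(n)-\gamma(n-a))\leq a\gamma(g)$ for $a<g/2$. So there is an $n\in(g/2,g]$ with
$$\gamma(n)-\gamma(n-w_0)\leq\sigma,\qquad\gamma(n)-\gamma(n-4\Delta)\leq s.$$
Put $k=\gamma(n)$. We have $\sigma=o(\Delta^2)$ and $s\leq g^2/400$, while $k>g^2/40$ by Corollary \ref{quadratic}.

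We start with a pencil of degree $k$ on a generic abelian $n$-fold, and with $E=0$. We repeatedly degenerate and replace the pencil by that of a large vertex. The dimension will never fall below $n-4\Delta\geq g/3$. Every large vertex we meet therefore has degree at least $k-s$. In particular, it has at most $s$ spare points, and at most $s$ sheets are lost in the whole process. We will always have $\dim E\leq4\Delta$. The degree and dimension hypotheses of Propositions \ref{formal}, \ref{steep} and \ref{rank} will hold because
$$3s<k\qquad\text{and}\qquad3s+2\sigma+4\Delta+1\leq(g/3)^2/5.$$
We keep the same names for objects after specializing them.

\emph{First degeneration.} Take a steep degeneration of rank $w_0$. Its large vertices have at most $\sigma$ spare points. By Proposition \ref{steep}(1), $\beta$ is supported on a set $P_0$ of at most $2\sigma$ points. Pass to any large vertex. From now on, \eqref{drop} shows that the current pencil satisfies
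\begin{equation}\label{invariant}
\beta=\sum_{p\in P_0}a_p[p]-\sum_{p\in P}d_p[p]\quad\text{in }Z(A,E).
\end{equation}
Here $P$ lists the spare points of the vertices chosen so far, the $d_p$ are positive integers, and $\sum d_p\leq s$.

\emph{Second degeneration.} Use Proposition \ref{exist}(1) with rank $\Delta$, and pass to the vertex given by Proposition \ref{steep}(2). The space $E$ is now spanned by $w_0+\Delta$ points which, together with $A$, are generic. We also have $\Delta$ sections $f_i$. Outside one fiber, their zeros and poles map to the span $M$ of $E$, $P_0$ and $P$.

\emph{Projection and third degeneration.} Apply Lemma \ref{hecke} with $\delta=\Delta$ and $r=\lfloor\Delta^2/8\rfloor$, and replace $A$ by $A_1$. Relation \eqref{invariant} persists. Powers of the $f_i$ are sections of the corresponding bundles $c^*L_{y_i}$. Apply Proposition \ref{exist}(3) to the $2$-free points $y_i,c(a_i),c(a_i')$. In the resulting degeneration, $z(a_i)-z(a_i')\notin\Q D$ for all $i$, and the $2r$ points $b(a_i),b(a'_i)$ are $1$-free.

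Now apply Proposition \ref{rank} with $w=\Delta$, and pass to $v_0$. At least $r$ of these $1$-free points lie in the span of $E$, $P_0$, $N$ and the enlarged list $P$. Let $\omega$ be a form which witnesses their freeness. The $\kappa$-span of the elements $p^*\omega$, $p\in P$, then has dimension at least
$$r-4\Delta-2\sigma-k/\Delta\geq\Delta^2/10,$$
since $k/\Delta\leq10^{-4}\Delta^2$. So $P$ contains a $1$-free set $P_1$ of at least $\Delta^2/10$ points.

\emph{Repeated degenerations.} By Proposition \ref{exist}(2), there is a steep degeneration of rank $w_0$ in which $P_1$ stays $1$-free. By Proposition \ref{steep}(1) and \eqref{invariant}, the class $\sum_{p\in P}d_p[p]$ is supported on $P_0$ and the spare points of two large vertices. Proposition \ref{formal} turns this into an identity in $\Sym^2(B_\Q/E')$. As the $d_p$ are positive, the tensor $\sum_{p\in P}d_p\,p^2$ has rank at least $|P_1|-4\Delta$. One of the two vertices therefore has at least
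$$\tfrac12\big(\Delta^2/10-4\Delta-2\sigma\big)\geq\Delta^2/25$$
spare points. Pass to this vertex.

Relation \eqref{invariant} still holds, and $P_1$ is still $1$-free. We can therefore perform the last step $\lfloor\Delta/w_0\rfloor$ times. Altogether the dimension falls by at most $w_0+\Delta+\Delta+1+\Delta\leq4\Delta$. The degree falls by at least $\lfloor\Delta/w_0\rfloor\Delta^2/25$, which has the order of $g^{9/4}/\log g$. For large $g$ this exceeds $s$, a contradiction.
\end{proof}

\section{Further observations}\label{further}

\subsection{Measures of irrationality}

\begin{corollary}
Let $A$ be a very general abelian variety of sufficiently large dimension $g$, and let $k\leq10^{-4}g^{9/4}$. Then $\Sym^kA$ contains no rational curve. Moreover, every variety with a nonconstant rational map to $A$ has degree of irrationality greater than $k$.
\end{corollary}

\begin{proof}
A rational curve in $\Sym^kA$ gives a cover of $\PP^1$ of degree at most $k$, some component of which maps nontrivially to $A$. Given a dominant map $X\dashrightarrow\PP^{\dim X}$ of degree at most $k$, the preimage of a general line has a component which is not contracted in $A$. In both cases we obtain a pencil of degree at most $k$ on $A$.
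\end{proof}

In particular, the bound holds for each of the invariants $\mathrm{irr}_d(A)$, $1\leq d\leq g$, considered in \cite{Ma}.

\subsection{Further questions}
We have not determined the order of growth of $\gamma(g)$, and we do not expect the exponent $9/4$ to be optimal. Complete intersections only give $\gamma(g)\leq g^{O(g)}$. Our exponent comes from two constraints. Proposition \ref{rank} requires $k/\Delta$ to be small compared to $\Delta^2$, and Proposition \ref{formal} requires $k\Delta/g$ to be small compared to $g^2$. The second constraint alone stops this method at $g^3$. It remains open whether $\gamma(g)$ grows faster than every polynomial.

The argument of Corollary \ref{quadratic} applies to any positive-dimensional orbit of zero-cycles for rational equivalence. The proof of Theorem \ref{main}, however, uses the fact that $\PP^1$ degenerates to a tree. We do not know whether the least degree of a positive-dimensional orbit is also superquadratic.

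\begin{thebibliography}{BDELU}

\bibitem[ABBR]{ABBR} O. Amini, M. Baker, E. Brugall\'e, and J. Rabinoff, \emph{Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta}, Res. Math. Sci. \textbf{2} (2015).

\bibitem[ACZ]{ACZ} Y. Andr\'e, P. Corvaja, and U. Zannier, \emph{The Betti map associated to a section of an abelian scheme}, with an appendix by Z. Gao, Invent. Math. \textbf{222} (2020).

\bibitem[AP]{AP} A. Alzati and G. P. Pirola, \emph{Rational orbits on three-symmetric products of abelian varieties}, Trans. Amer. Math. Soc. \textbf{337} (1993), 965--980.

\bibitem[BDELU]{BDELU} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, and B. Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem[BJ]{BJ} S. Boucksom and M. Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. \textbf{4} (2017).

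\bibitem[BL]{BL} S. Bosch and W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology \textbf{30} (1991), 653--698.

\bibitem[BPR]{BPR} M. Baker, S. Payne, and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. \textbf{605} (2013).

\bibitem[BR]{BR} M. Baker and J. Rabinoff, \emph{The skeleton of the Jacobian, the Jacobian of the skeleton, and lifting meromorphic functions from tropical to algebraic curves}, arXiv:1308.3864.

\bibitem[CM]{CM} N. Chen and O. Martin, \emph{A primer on measures of irrationality}, arXiv:2509.03783.

\bibitem[CMNP]{CMNP} E. Colombo, O. Martin, J. C. Naranjo, and G. P. Pirola, \emph{Degree of irrationality of a very general abelian variety}, arXiv:1906.11309.

\bibitem[DG]{DG} J. van Dobben de Bruyn and D. Gijswijt, \emph{Treewidth is a lower bound on graph gonality}, Algebr. Comb. \textbf{3} (2020).

\bibitem[EGS]{EGS} P. Engel, O. de Gaay Fortman, and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, preprint, 2025.

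\bibitem[ES]{ES} P. Engel and S. Schreieder, \emph{On the degree of subvarieties on abelian varieties}, arXiv:2606.31894.

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[G]{G} Z. Gao, \emph{Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compos. Math. \textbf{156} (2020), arXiv:1806.01408.

\bibitem[Ma]{Ma} O. Martin, \emph{On a conjecture of Voisin on the gonality of very general abelian varieties}, arXiv:1902.01311.

\bibitem[Mu]{Mu} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1969), 195--204.

\bibitem[P]{P} G. P. Pirola, \emph{Curves on generic Kummer varieties}, Duke Math. J. \textbf{59} (1989), 701--708.

\bibitem[V1]{V1} C. Voisin, \emph{Chow ring and gonality of general abelian varieties}, Ann. H. Lebesgue \textbf{1} (2018), 313--332.

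\bibitem[V2]{V2} C. Voisin, \emph{On the Chow ring of very general abelian varieties and a question of Pirola}, arXiv:2607.07053.

\end{thebibliography}

\end{document}
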